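# A closed formula for the local intersection cohomology of graded Lie algebras

Claude

*Autonomous unpublished manuscript*

## Introduction

Let $G$ be a connected reductive group over $\mathbf C$ whose Lie algebra $\mathfrak g$ is graded by $\mathbf Z$ or by $\mathbf Z/m$. The connected subgroup $G_0$ with Lie algebra $\mathfrak g_0$ has finitely many nilpotent orbits in $\mathfrak g_1$. We study the polynomials $P_{\kappa',\kappa}$ which record the stalks of the intersection cohomology complexes of the orbit closures, with coefficients in irreducible equivariant local systems.

For $\mathbf Z$-gradings, Lusztig [L5] computed these polynomials by an algorithm which descends through Levi subgroups and alternates between $\mathfrak g_1$ and $\mathfrak g_{-1}$. It was applied to graded Hecke algebras in [C], and a different algorithm for $GL_n$ is given in [A]. For $\mathbf Z/m$-gradings, Lusztig and Yun gave an algorithm which leaves a question of indexing open [LY1], [LY2] (see [LY4, 0.2]). In [LY4] they gave a complete algorithm for the principal block of an inner grading. For $m=1$ there is the algorithm of [L2, §24].

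We prove a closed formula (Theorem 1.8). It holds for every grading by $\mathbf Z$ or $\mathbf Z/m$, inner or outer, and for all local systems at once. We write down one rational function $K$ in terms of the roots of $G_0$ and the weights of $\mathfrak g_1$. In a basis of class functions, each entry of the matrix of Verdier duality is a quotient of two limits of $K$. The $P_{\kappa',\kappa}$ are then explicit sums of products of coefficients of these quotients.

The formula involves no induction on $G$, no Fourier transform and no cuspidal data. Its index set is defined from the roots and weights, and one passes to local systems by the character tables of the component groups. The formula has signs, and we make no claim that it is faster to evaluate than the algorithms above. We also obtain a closed formula for the weight multiplicities of standard modules, which are found algorithmically in [L5, 4.6].

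The function $K$ arises by localizing the graph of the group action over a toroidal compactification of the group. Several tools are borrowed. The extraction of a $\chi_y$-genus as a limit along a cocharacter is taken from Weber [We] and Fehér, Rimányi and Weber [FRW]; we add an automorphism of finite order. The use of slices follows [KL], and the sum over chains follows Brenti [Bre]. The index set is modelled on the residual cosets of Heckman and Opdam (see [O]).

The formula is stated in Section 1. Section 2 contains the geometry that we need, and Section 3 the proof. Section 4 contains an example and the weight multiplicities.

*Notation.* Varieties are over $\mathbf C$ and sheaves have complex coefficients. The identity component of a group $\Gamma$ is $\Gamma^0$, and $Z_\Gamma(\cdot)$ denotes a centralizer. We fix an indeterminate $q$ and set
$$\phi(\xi)=\frac{1-q\xi}{1-\xi}.$$
For an operator $t$ on a vector space $U$ we set $\phi(t|U)=\det(1-qt)/\det(1-t)$.

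## 1. A formula

**1.1.** Let $\vartheta$ be an automorphism of $G$ with $\vartheta^m=1$, and let $\zeta$ be a primitive $m$-th root of $1$. For $j\in\mathbf Z$ let $\mathfrak g_j$ be the $\zeta^j$-eigenspace of $\vartheta$. Put $G_0=(G^\vartheta)^0$ and $V=\mathfrak g_1$. Let $\mathcal N$ be the set of nilpotent elements of $V$.

Another piece $\mathfrak g_n$ is treated by regrading the subalgebra $\sum_j\mathfrak g_{jn}$. The space $L_nG$ attached in [L5] to a cocharacter $\iota$ is obtained by taking $m$ a large prime, $\vartheta=\mathrm{Ad}\,\iota(\zeta')$ with $\zeta'$ of order $m$, and $\zeta=\zeta'^n$.

**1.2.** Let $\mathcal I$ be the set of pairs $\kappa=(\mathcal O,\mathcal L)$, where $\mathcal O$ is a $G_0$-orbit in $\mathcal N$ and $\mathcal L$ is an irreducible equivariant local system on it. We also write $\kappa=(x,\rho)$, where $x\in\mathcal O$ and $\rho$ is the corresponding representation of $A_x=\pi_0Z_{G_0}(x)$. Put $\kappa^*=(\mathcal O,\mathcal L^*)$.

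Let $IC_\kappa$ be the intersection cohomology complex which is $\mathcal L$, in degree $0$, on $\mathcal O$. Its odd cohomology sheaves vanish ([LY2, §14], or 2.6 below). For $\kappa'=(\mathcal O',\mathcal L')$ put
$$P_{\kappa',\kappa}=\sum_i\,[\mathcal H^{2i}IC_\kappa|_{\mathcal O'}:\mathcal L']\,q^i .$$
The matrix $P$ is unitriangular. We define the matrix $R$ of Verdier duality by
$$\sum_{\kappa''}R_{\kappa',\kappa''}(q)P_{\kappa'',\kappa}(q)=q^{\dim\mathcal O-\dim\mathcal O'}P_{\kappa',\kappa}(q^{-1}).\tag{a}$$

**1.3.** Let $H=G_0\times\mathbf C^*$ act on $V$ by $(g,z)v=z^2\mathrm{Ad}(g)v$. Let $T=T_0\times\mathbf C^*$ be a maximal torus of $H$, of dimension $r$, with Weyl group $W$ and set of roots $\Phi$. Let $\Psi$ be the multiset of weights of $T$ on $V$. None of these weights is trivial.

A coset $L$ of a subtorus $S_L$ of $T$ is called *residual* if $S_L\not\subset T_0$ and
$$|\{\beta\in\Psi;\ \beta|_L=1\}|-|\{\alpha\in\Phi;\ \alpha|_L=1\}|=\operatorname{codim}L .$$
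Let $\mathcal J$ be the set of $W$-orbits of residual cosets.

The trace form of a faithful representation of $G$ is positive definite on the cocharacters of $T_0$. For residual $L$, let $\lambda_L$ be the unique rational cocharacter of $S_L$ of the form $(-h,1)$ with $h$ orthogonal to the cocharacters of $S_L\cap T_0$. Put
$$c(L)=|\{\beta\in\Psi;\ \langle\beta,\lambda_L\rangle>0\}|-|\{\alpha\in\Phi;\ \langle\alpha,\lambda_L\rangle>0\}|.$$

**Lemma 1.4.** *There is a canonical bijection $L\leftrightarrow(x,a)$ between $\mathcal J$ and the $G_0$-conjugacy classes of pairs $x\in\mathcal N$, $a\in A_x$. Here $x$ is a general point of $V^L$, and $a$ is the component of the stabilizer of $x$ in $H$ which contains $L$. The cocharacter $\lambda_L$ is integral, $L$ has points of finite order, and $c(L)$ is the codimension in $V$ of the orbit of $x$.*

The proof is in 3.1.

**1.5.** The kernels of the elements of $\Phi\cup\Psi$ divide the real cocharacter space of $T$ into open chambers. For a chamber $C$ define two rational functions on $T$:
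$$\omega_C=\prod_{\alpha\in\Phi,\ \alpha|_C>0}\phi(\alpha)\prod_{\beta\in\Psi,\ \beta|_C>0}\phi(\beta)^{-1},\qquad
\theta_C=\sum_{\xi\in X^*(T),\ \xi|_C\le0}\xi .$$
The second is the generating function of the lattice points in a pointed rational cone. Put
$$K(s,t)=\sum_{w\in W}\sum_C\theta_C\big(s\,w(t)^{-1}\big)\,\omega_C(s)\,\omega_{-C}(w(t)).$$
This rational function on $T\times T$ is invariant under $W\times W$.

**Lemma 1.6.** (a) *$K(s,t)\prod_{\beta\in\Psi}(1-q\beta(s))(1-q\beta(t))$ is a Laurent polynomial.*

(b) *Let $L',L$ be residual, and let $s\in L'$, $t\in L$ have finite order. Then*
$$D(L',L)=q^{c(L')}\lim_{z\to\infty}K\big(s\lambda_{L'}(z),\,t\lambda_L(z)^{-1}\big)$$
*exists and is independent of $s,t$. We have $D(L,L)\neq0$, and*
$$\mathbf R_{L',L}=D(L',L)/D(L,L)$$
*is a polynomial in $q$.*

The proof is in 3.2 and 3.3.

**1.7.** Let $\mathbf R^{(j)}_{L',L}$ be the coefficient of $q^j$ in $\mathbf R_{L',L}$. Put
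$$\mathbf P_{L',L}=\sum(-1)^k\,\mathbf R^{(j_1)}_{L_0,L_1}\cdots\mathbf R^{(j_k)}_{L_{k-1},L_k}\;q^{j_1+\dots+j_k}.$$
The sum is over all $k\ge0$, all sequences $L'=L_0,L_1,\dots,L_k=L$ in $\mathcal J$ with $c(L_0)>\dots>c(L_k)$, and all $j_1,\dots,j_k\ge0$ such that
$$2(j_i+\dots+j_k)<c(L_{i-1})-c(L)\qquad(1\le i\le k).$$

Let $\mathbf X$ be the direct sum of the character tables of the groups $A_x$. Thus $\mathbf X_{L,\kappa}=\operatorname{tr}\rho(a)$ if $L\leftrightarrow(x,a)$ and $\kappa=(x,\rho)$, and $\mathbf X_{L,\kappa}=0$ if $L$ and $\kappa$ belong to different orbits.

**Theorem 1.8.** *For every grading as in 1.1,*
$$R=\mathbf X^{-1}\mathbf R\,\mathbf X,\qquad P=\mathbf X^{-1}\mathbf P\,\mathbf X .$$

The proof is in 3.3 and 3.4.

## 2. Slices, Hodge types and limits

**2.1.** Let $x\in\mathcal N$. Choose an $\mathfrak{sl}_2$-triple $(x,h,f)$ with $h\in\mathfrak g_0$ and $f\in\mathfrak g_{-1}$ [LY1, 2.3]. We regard $h$ as a cocharacter and put $\lambda_x(z)=(h(z)^{-1},z)$. The stabilizer $H_x$ has the Levi factor
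$$\Gamma_x=Z_{G_0}(x,h,f)\times\lambda_x(\mathbf C^*).$$
Hence $\pi_0(H_x)=A_x$, and $H$ and $G_0$ have the same orbits and equivariant local systems on $\mathcal N$.

Let $N_x=V\cap\ker\operatorname{ad}f$. There is an exact sequence of $\Gamma_x$-modules
$$0\to\mathfrak h_x\to\mathfrak h\to V\to N_x\to0 .\tag{a}$$
By $\mathfrak{sl}_2$-theory, $\lambda_x$ has positive weights on $N_x$. Its weights on $\mathfrak h_x$ are $\le0$, and the zero weight space is $\operatorname{Lie}\Gamma_x$. The slice $\Sigma_x=x+N_x$ is therefore contracted to $x$ by $\lambda_x$. It is transversal to all $H$-orbits in $V$, and it meets the orbit of $x$ only in $x$.

**2.2.** We use mixed Hodge modules [S], with scalars extended to $\mathbf C$. Local systems with finite monodromy are given type $(0,0)$. For a graded mixed Hodge structure $B$ put
$$E(B)=\sum_{k,i,j}(-1)^kh^{i,j}(B^k)u^iv^j .$$
We call $B$ *pure* if each $B^k$ has weight $k$, and *Tate* if $h^{i,j}(B^k)=0$ whenever $i\ne j$. The Tate property passes to subquotients and extensions.

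(a) *We have $H^*(\Sigma_x,IC_\kappa)=(IC_\kappa)_x$, and this is pure.*

The equality follows from the contraction. By transversality $IC_\kappa|_{\Sigma_x}$ is pure. In degree $k$ the left side thus has weights $\ge k$, and the right side has weights $\le k$.

(b) *The direct image of an equivariant intersection cohomology complex with finite monodromy, under a proper equivariant map to $\mathcal N$, has the form $\bigoplus B_\kappa\otimes IC_\kappa$ with $B_\kappa$ pure.*

This is Saito's decomposition theorem, together with the fact that a polarizable variation with finite monodromy becomes constant on a finite cover.

(c) *A pure $B$ is Tate if and only if $E(B)(u,u^{-1})$ is constant.*

Indeed, all contributions to the coefficient of $u^n$ have the sign $(-1)^n$.

(d) *If $\mathbf C^*$ acts on $Y$ and $\mathcal F$ has finite monodromy, then $H_c^*(Y,\mathcal F)$ and $H_c^*(Y^{\mathbf C^*},\mathcal F)$ have the same $E(u,u^{-1})$.*

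Indeed, the complement of the fixed locus can be partitioned into pieces $Y_1\times\mathbf C^*$ with $Y_1$ connected. On such a piece $\mathcal F$ is a sum of external products. The factor $\mathbf C^*$ contributes $0$ or $uv-1$.

Let $\tilde P_{\kappa',\kappa}(u,v)$ be $E$ of the multiplicity space of $\rho'$ in $(IC_\kappa)_{x'}$, where $\kappa'=(x',\rho')$. In 2.3–2.6 we show that the stalks of $IC_\kappa$ are Tate. For ordinary Springer fibres this property is known from [DLP].

**2.3.** In 2.3 and 2.4 we take $m=1$. Let $Q$ be a parabolic subgroup of $G$ with Levi subgroup $M$, and let $\mathfrak u_Q$ be the nilradical of its Lie algebra. Let $\mathcal E$ be a cuspidal local system on a nilpotent orbit $\mathcal C\subset\mathfrak m$. We keep the letter $\mathcal E$ for the local systems deduced from it. Let $I$ be the direct image with proper supports of $\mathcal E$ under
$$\dot{\mathfrak g}=G\times^Q(\mathcal C+\mathfrak u_Q)\to\mathcal N .$$
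We use the following results of Lusztig ([L1, 1.2, 2.8, 6.5], [L3, 2.2]).

(a) The elements of $\mathcal C$ are distinguished in $\mathfrak m$. The system $\mathcal E$ is clean, that is, its intersection cohomology extension is its extension by zero. If $y$ lies in a proper parabolic subalgebra of $\mathfrak m$ with nilradical $\mathfrak n$, then $H_c^*((y+\mathfrak n)\cap\mathcal C,\mathcal E)=0$.

(b) The fibre of $\dot{\mathfrak g}$ over a point of $\mathcal O$ has dimension at most $(\dim\dot{\mathfrak g}-\dim\mathcal O)/2$. The complex $I[\dim\dot{\mathfrak g}]$ is perverse. Every $IC_\kappa$ occurs, up to shift, in some $I$.

By cleanness, 2.2(b) applies to $I$. By (b), each $B_\kappa$ is a summand of the top-degree compactly supported cohomology of a fibre. Hence $B_\kappa$ is Tate.

**2.4.** We show:

(a) *The stalks of $I$ are Tate.*

Let $I'$ come from $(Q',M',\mathcal C',\mathcal E')$. We first check that $H_c^*(\mathcal N,I\otimes I')$ is Tate. Partition $\dot{\mathfrak g}\times_{\mathcal N}\dot{\mathfrak g}'$ by the relative position of the two parabolic subgroups. After conjugating the second datum, a piece is
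$$G\times^{Q\cap Q'}F,\qquad F=(\mathcal C+\mathfrak u_Q)\cap(\mathcal C'+\mathfrak u_{Q'}),$$
and we may assume that $M,M'$ share a maximal torus. The fibre of the projection $F\to\mathfrak m\cap\mathfrak m'$ over $y$ is
$$\big((y+\mathfrak m\cap\mathfrak u_{Q'})\cap\mathcal C\big)\times\big((y+\mathfrak m'\cap\mathfrak u_Q)\cap\mathcal C'\big)\times(\mathfrak u_Q\cap\mathfrak u_{Q'}).$$
By 2.3(a), the piece contributes nothing unless $M=M'$ and $\mathcal C=\mathcal C'$. In that case its contribution is, up to shift and Tate twist, a sum of summands of $H_c^*(G/Z_M(e)^0)$, where $e\in\mathcal C$. The group $Z_M(e)^0$ is an extension of a torus by a unipotent group. The cohomology of $G$ modulo a torus is Tate, by the Bruhat decomposition. This proves the assertion about $I\otimes I'$.

Since the $B_\kappa$ are Tate, it follows that the matrix
$$\Omega_{\kappa_1,\kappa_2}=E\big(H_c^*(\mathcal N,IC_{\kappa_1}\otimes IC_{\kappa_2})\big)$$
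has entries in $\mathbf Z[uv]$. As in [L2, §24], the partition into orbits gives $\Omega={}^t\tilde P\Lambda\tilde P$. Here $\Lambda$ is block diagonal, with entries $E(H_c^*(\mathcal O,\mathcal L_1\otimes\mathcal L_2))$. Each block is nonsingular, because its part of top degree is $(uv)^{\dim\mathcal O}$ times a permutation matrix.

The diagonal blocks of the block triangular matrix $\tilde P$ are identity matrices. Gaussian elimination therefore expresses $\tilde P$ rationally in terms of $\Omega$, so $\tilde P$ depends only on $uv$. By 2.2(a),(c) the stalks of each $IC_\kappa$ are Tate. This proves (a).

**2.5.** We return to general $m$ and recall spiral induction from [LY1]. Let $\mu$ be a rational cocharacter of $G_0$. For $j\in\mathbf Z$ let $\mathfrak p_j$, $\mathfrak m_j$, $\mathfrak u_j$ be the parts of $\mathfrak g_j$ of $\mu$-weight $\ge j$, $=j$, $>j$. Then $\mathfrak m=\bigoplus\mathfrak m_j$ is the Lie algebra of a connected reductive group $M$. Moreover $\mathfrak p_0$ is the Lie algebra of a parabolic subgroup $P_0=M_0U_0$ of $G_0$.

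Let $(\mathcal C,\mathcal E)$ be cuspidal for $M$, with $\mathcal C_1=\mathcal C\cap\mathfrak m_1$ nonempty. By [L4, 4.4], $\mathcal C_1$ is the open $M_0$-orbit in $\mathfrak m_1$, and $\mathcal E|_{\mathcal C_1}$ is irreducible and clean. The spiral induction $I^\mu$ is the direct image with proper supports of $\mathcal E$ under $G_0\times^{P_0}(\mathcal C_1+\mathfrak u_1)\to\mathcal N$. Its stalk at $x$ is $H_c^*(Y_x,\mathcal E)$, where
$$Y_x=\{gP_0\in G_0/P_0;\ g^{-1}x\in\mathcal C_1+\mathfrak u_1\}.$$
This stalk is pure by 2.2(a),(b). We show:

(a) *$H_c^*(Y_x,\mathcal E)$ is Tate.*

The cocharacter $h$ of 2.1 acts on $Y_x$. By 2.2(c),(d) it suffices to treat the fixed locus $Y_x^h$. Let $G'$ and $\mathfrak g'=\bigoplus\mathfrak g'_j$ be attached to $h/2$ as $M$ and $\mathfrak m$ are attached to $\mu$. Then $G'_0=Z_{G_0}(h)$, and $x$ lies in the open $G'_0$-orbit of $\mathfrak g'_1$.

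The variety $(G_0/P_0)^h$ is a finite disjoint union of closed $G'_0$-orbits. Let $Y^1$ be a nonempty intersection of one of them with $Y_x$. After conjugating the inducing datum, we may assume that $Y^1$ contains the base point and that $h$ commutes with $\mu$.

Write $x=e+n$ with $e\in\mathcal C_1$ and $n\in\mathfrak u_1$. Both $\mu$ and $h/2$ have weight $1$ on $e$. As $e$ is distinguished in $\mathfrak m$, the cocharacter $\mu-h/2$ is central in $M$. Hence $M\subset G'$, and $\mu-h/2$ defines a parabolic subgroup $Q$ of $G'$ with Levi subgroup $M$ and Lie algebra $\bigoplus(\mathfrak p_j\cap\mathfrak g'_j)$. Thus $Y^1$ is open and closed in $Y'^h$, where
$$Y'=\{gQ\in G'/Q;\ g^{-1}x\in\mathcal C+\mathfrak u_Q\}.$$

Each part of $Y'^h$ lying in one $G'_0$-orbit is the fibre over $x$ of a map
$$G'_0\times^{Q\cap G'_0}\big((\mathcal C+\mathfrak u_Q)\cap\mathfrak g'_1\big)\to\mathfrak g'_1,$$
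for a suitable conjugate of $(Q,M,\mathcal C,\mathcal E)$ with $h$ in $M$. The direct image of $\mathcal E$ under this map is pure, by the cleanness in [L4, 4.4]. Since $x$ is in the open orbit, $H_c^*(Y'^h,\mathcal E)$ is pure. By 2.4(a) for $G'$ and 2.2(c),(d), it is Tate. So is its summand $H_c^*(Y^1,\mathcal E)$, and (a) follows.

**2.6.** We show:

(a) *The stalks of every $IC_\kappa$ are Tate. They vanish in odd degrees, and $\tilde P(u,v)=P(uv)$.*

We may replace $G$ by the simply connected cover of its derived group. This changes neither $\mathcal N$ nor the orbits, and it can only enlarge $\mathcal I$. By [LY1, §7], a shift of $IC_\kappa$ is then a summand of some $I^\mu$. Thus $B_\kappa\neq0$ in the decomposition 2.2(b) of $I^\mu$. The stalk at a point of $\mathcal O$ shows, by 2.5(a), that $B_\kappa$ is Tate. The other stalks then show that all stalks of $IC_\kappa$ are Tate. The remaining assertions follow from purity.

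**2.7.** For $\kappa=(\mathcal O,\mathcal L)$ and $\kappa'=(x',\rho')$, let $\tilde R_{\kappa',\kappa}(u,v)$ be $E$ of the multiplicity space of $\rho'$ in $H_c^*(\mathcal O\cap\Sigma_{x'},\mathcal L)$. We show:

(a) *$\tilde R(u,v)=R(uv)$, and $R_{\kappa'^*,\kappa^*}=R_{\kappa',\kappa}\in\mathbf Z[q]$.*

Put $\delta=\dim\mathcal O-\dim\mathcal O'$. By Poincaré duality on the slice and 2.2(a), $H_c^k(\Sigma_{x'},IC_\kappa)$ is dual to $\mathcal H_{x'}^{2\delta-k}(IC_{\kappa^*})(\delta)$. Computing the same cohomology from the partition into orbits gives
$$\sum_{\kappa''}\tilde R_{\kappa',\kappa''}\tilde P_{\kappa'',\kappa}=(uv)^\delta\tilde P_{\kappa'^*,\kappa^*}(u^{-1},v^{-1}).$$
Complex conjugation of coefficients gives $P_{\kappa'^*,\kappa^*}=P_{\kappa',\kappa}$. Now (a) follows from 2.6(a) and 1.2(a).

**2.8.** For an automorphism $b$ of finite order of a variety $Z$ put
$$\chi(Z;b)=\sum_{k,p}(-1)^kq^p\operatorname{tr}\big(b^*,\mathrm{Gr}_F^pH_c^k(Z)\big).$$
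This is additive for partitions into $b$-stable locally closed subsets.

Let $\Gamma$ be a connected reductive group with maximal torus $T_\Gamma$, and let $U$ be a $\Gamma$-module. Let $X$ be a smooth projective $\Gamma$-variety with finitely many $T_\Gamma$-fixed points. Let $\mathcal V\subset X\times U$ be a $\Gamma$-stable subbundle, with quotient $\mathcal Q$. For $t\in T_\Gamma$ put
$$F_X(t)=\sum_{p\in X^{T_\Gamma}}\phi(t|T_pX)\,/\,\phi(t|\mathcal Q_p).$$
Write $\Lambda_y=\sum y^i\Lambda^i$. By the holomorphic Lefschetz formula [CG, 5.11]:

(a) *$\det(1-qt|U)F_X(t)$ is the Lefschetz number of $t^*$ on $\Lambda_{-q}(T^*X\oplus\mathcal V^*)\Lambda_{-1}(\mathcal Q^*)$. In particular it is a Laurent polynomial.*

Let $\Sigma=y+N$ be an affine subspace of $U$ transversal to all $\Gamma$-orbits. Let $b\in T_\Gamma$ have finite order, and let $\gamma$ be a cocharacter of $T_\Gamma$. Assume that both fix $y$ and preserve $N$, and that $N^\gamma=0$. Let $N^+$ be the sum of the positive weight spaces of $\gamma$ in $N$. We show:
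$$\chi\big(\{(p,v)\in\mathcal V;\ v\in y+N^+\};\,b\big)=q^{\dim N^+}\lim_{z\to\infty}F_X(b\gamma(z)).\tag{b}$$

Let $\tilde\Sigma=\mathcal V\cap(X\times\Sigma)$. By transversality it is smooth, and it is the transversal zero locus of the tautological section of $\mathcal Q$ on $X\times\Sigma$. Let $B$ be the group generated by $b$ and $\gamma(\mathbf C^*)$. If $z$ is not a root of unity, $b\gamma(z)$ generates a dense subgroup of $B$. Since $N^\gamma=0$, the variety $\tilde\Sigma^\gamma$ is projective, and $\tilde\Sigma^B$ is the transversal zero locus of a section of $\mathcal Q^B$ on $X^B$.

Compute the Lefschetz number in (a) for $b\gamma(z)$ on $X^B$. By the Koszul resolution, the factor $\Lambda_{-1}((\mathcal Q^B)^*)$ is the class of the structure sheaf of $\tilde\Sigma^B$. On $\tilde\Sigma^B$ we have $T\tilde\Sigma=TX+N-\mathcal Q$ in equivariant $K$-theory. Hence
$$F_X(b\gamma(z))\,\phi(b\gamma(z)|N)=\chi\Big(\tilde\Sigma^B,\ \Lambda_{-q}(T^*\tilde\Sigma^B)\,\frac{\Lambda_{-q}(\nu^*)}{\Lambda_{-1}(\nu^*)}\Big).$$
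The right side is a coherent Euler characteristic. In it $\nu$ is the normal bundle of $\tilde\Sigma^B$ in $\tilde\Sigma$, and each eigenbundle of $\nu$ is weighted by the eigenvalue of $b\gamma(z)$ on it.

Let $z\to\infty$. The factor $\phi(b\gamma(z)|N)$ tends to $q^{\dim N^+}$. In the last fraction, a Chern root of positive $\gamma$-weight contributes $q$, and one of negative weight contributes $1$. The part of $\nu$ of weight $0$ is the normal bundle of $\tilde\Sigma^B$ in $\tilde\Sigma^\gamma$. By the Lefschetz formula for $b$ on $\tilde\Sigma^\gamma$ and the Hodge decomposition, the right side tends to
$$\sum_dq^d\chi(\tilde\Sigma^\gamma_d;b).$$
Here $\tilde\Sigma^\gamma_d$ is the union of the components along which $T\tilde\Sigma$ has exactly $d$ positive weights.

By the Białynicki-Birula theorem, this sum is $\chi(\,\cdot\,;b)$ of the set of points of $\tilde\Sigma$ which have a limit under $\gamma(z)$ as $z\to0$. As $X$ is projective, that set is the inverse image of $y+N^+$. This proves (b).

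Finally, let $X^\circ\subset X$ be the complement of a $\Gamma$-stable simple normal crossing divisor. Let $X_J$ run over the intersections of its components, including $X_\emptyset=X$. By additivity:

(c) *Statement (b) remains true if $p$ is restricted to $X^\circ$ and $F_X$ is replaced by $F_{X^\circ}=\sum_J(-1)^{|J|}F_{X_J}$.*

## 3. Proof of the formula

**3.1.** We prove Lemma 1.4. Let $x\in\mathcal N$. Represent a given element of $A_x$ by $a\in\Gamma_x$ of finite order, and let $S$ be a maximal torus of $Z_{\Gamma_x}(a)^0$. By the conjugacy of Cartan subgroups [BD, IV.4], the coset $L=aS$ depends, up to $\Gamma_x^0$-conjugacy, only on the component of $a$. The element $a$ is semisimple in the connected group $Z_H(S)$. After an $H$-conjugation we therefore have $L\subset T$, and this determines $L$ up to $W$.

The cocharacter $\lambda_x$ is central in $\Gamma_x$, so it lies in $S$. Hence $N_x^L=0$ and $\mathfrak h_x^L=\operatorname{Lie}S$. Taking $L$-invariants in 2.1(a) gives
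$$0\to\operatorname{Lie}S\to\mathfrak h^L\to V^L\to0 .$$
Counting dimensions shows that $L$ is residual. The sequence also shows that $x$ lies in the open $Z_H(L)^0$-orbit of $V^L$. So $L$ determines the class of $(x,a)$, and our map to $\mathcal J$ is injective.

Conversely, let $L$ be residual. Since $S_L\not\subset T_0$, the space $V^L$ lies in a nonzero weight space of a cocharacter of $T_0$. Hence $V^L\subset\mathcal N$. For $y\in V^L$ we have $\mathfrak hy\cap V^L=\mathfrak h^Ly$, so each $H$-orbit meets $V^L$ in finitely many $Z_H(L)^0$-orbits. Thus there is an open orbit in $V^L$; let $x$ lie in it. Then
$$\dim Z_{H_x}(L)=\dim\mathfrak h^L-\dim V^L=\dim S_L .$$
The diagonalizable group generated by $L$ lies in a Levi factor of $H_x$. We may choose the triple so that this factor is $\Gamma_x$. Then $Z_{\Gamma_x}(L)^0=S_L$. Consequently $L$ contains an element $a$ of finite order, and $S_L$ is a maximal torus of $Z_{\Gamma_x}(a)^0$. This proves surjectivity.

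The element $h=[x,f]$ is orthogonal to the centralizer of $x$ in $\mathfrak g$. Hence $\lambda_L=\lambda_x$. The part of 2.1(a) of positive weight gives $c(L)=\dim N_x$. The lemma is proved.

**3.2.** Let $H\times H$ act on $H$ by $(s,t)g=sgt^{-1}$, and on $U=V\oplus V$ factor by factor. The map
$$g\mapsto\{(gv,v);\ v\in V\}$$
from $H$ to a Grassmannian of $U$ is equivariant. Take the closure of its graph in the product of the Grassmannian with a projective equivariant compactification of $H$. This closure is dominated by a smooth projective toroidal compactification $X$ of $H$ [BK, §6.2]. We obtain a subbundle $\mathcal V\subset X\times U$.

We recall the structure of such an $X$ ([BK, §6.2], [Bri]). The complement of $X^\circ=H$ is a simple normal crossing divisor. The closure $\bar T$ is a smooth complete toric variety whose fan subdivides the Weyl chambers. For a maximal cone $\sigma$, let $\xi_1,\dots,\xi_r$ be the basis of $X^*(T)$ generating the dual cone. These are coordinates on a chart $\bar T_\sigma$ with origin $p_\sigma$. Let $U^\pm_\sigma$ be the unipotent groups defined by the roots which are positive, respectively negative, on $\sigma$. Then
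$$U_\sigma^+\times\bar T_\sigma\times U_\sigma^-\to X,\qquad(u,p,u')\mapsto upu',$$
is an open embedding, and in this chart the boundary is $\xi_1\cdots\xi_r=0$. The $T\times T$-fixed points of $X$ are the points $p_\sigma w$, with $\sigma$ maximal and $w\in W$, and these are distinct.

We show:
$$F_{X^\circ}=(q-1)^rK.\tag{a}$$

The fibre $\mathcal V_{p_\sigma}$ is the limit, as $z\to0$, of the graph of $\gamma(z)$, for any $\gamma$ in the interior of $\sigma$. On the $\beta$-weight space, this limit is the second summand of $U$ if $\langle\beta,\gamma\rangle>0$, and the first if $\langle\beta,\gamma\rangle<0$. Since the limit does not depend on $\gamma$, the interior of $\sigma$ lies in a single chamber $C$.

It follows that the eigenvalues of $(s,t)$ on $\mathcal Q_{p_\sigma}$ are the $\beta(s)$ with $\beta|_C>0$ and the $\beta(t)$ with $\beta|_C<0$. Its eigenvalues on $T_{p_\sigma}X$ are the $\alpha(s)$ with $\alpha|_C>0$, the $\alpha(t)$ with $\alpha|_C<0$, and the $\xi_i(st^{-1})$.

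The alternating sum in 2.8(c) replaces each factor $\phi(\xi_i)$ by
$$\phi(\xi_i)-1=\frac{q-1}{1-\xi_i^{-1}} .$$
The contribution of $p_\sigma$ to $F_{X^\circ}(s,t)$ is therefore
$$(q-1)^r\,\omega_C(s)\,\omega_{-C}(t)\prod_i\big(1-\xi_i(st^{-1})^{-1}\big)^{-1}.$$
The contribution of $p_\sigma w$ is obtained by replacing $t$ with $w(t)$.

Polarity of cones and the lattice point generating function are both valuations, and the latter vanishes on cones containing a line [BP]. The polar of a cone of dimension less than $r$ contains a line. Hence
$$\sum_{\sigma\subset\bar C}\prod_i(1-\xi_i^{-1})^{-1}=\theta_C .$$
This proves (a). Lemma 1.6(a) now follows from 2.8(a), applied to each $X_J$.

**3.3.** Let $L'\leftrightarrow(x',a')$ and $L\leftrightarrow(x,a)$, with $L'\subset\Gamma_{x'}$ and $L\subset\Gamma_x$ as in 3.1. Let $s\in L'$ and $t\in L$ have finite order. We apply 2.8(c) to the data of 3.2, with
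$$\Sigma=\Sigma_{x'}\times\Sigma_x,\qquad b=(s,t),\qquad\gamma=(\lambda_{x'},\lambda_x^{-1}).$$
Then $N^+=N_{x'}$, and the variety in 2.8(c) is
$$Z=\{g\in H;\ gx\in\Sigma_{x'}\}.$$
By 3.2(a), the limit in 1.6(b) exists and
$$(q-1)^rD(L',L)=\chi(Z;(s,t)).\tag{a}$$
This is independent of $s$ and $t$, because connected groups act trivially on cohomology.

Put $\bar Z=Z/H_x^0$. The map $Z\to\bar Z$ is a principal bundle for a connected group, so its direct image sheaves are constant. Through the identity $s(gk)t^{-1}=(sgt^{-1})(tkt^{-1})$, the element $(s,t)$ acts on the cohomology of the fibre as $\mathrm{Ad}\,t$. The Leray spectral sequence gives
$$\chi(Z;(s,t))=e_L\,\chi(\bar Z;(s,t)),\qquad e_L=\chi(H_x^0;\mathrm{Ad}\,t).$$
The cohomology of a connected linear group is Tate, so $e_L$ is monic of degree $\dim H_x$.

Next, $\bar Z$ is an $A_x$-covering of $\mathcal O\cap\Sigma_{x'}$, where $\mathcal O=Hx$. For $\kappa=(x,\rho)$ we have
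$$H_c^*(\mathcal O\cap\Sigma_{x'},\mathcal L)=(H_c^*(\bar Z)\otimes\rho)^{A_x}.$$
By 2.7(a) at $(u,v)=(q,1)$,
$$\chi(\bar Z;(s,t))=\sum_{\rho',\rho}\operatorname{tr}\rho'(a'^{-1})\,R_{(x',\rho'),(x,\rho)}\operatorname{tr}\rho(a).$$
Replace $\rho',\rho$ by their duals and use 2.7(a) again. We obtain
$$(q-1)^rD(L',L)=e_L\sum_{\rho',\rho}\operatorname{tr}\rho'(a')\,R_{(x',\rho'),(x,\rho)}\operatorname{tr}\rho(a^{-1}).\tag{b}$$

The diagonal blocks of $R$ are identity matrices. So for $L'=L$, (b) reads
$$(q-1)^rD(L,L)=e_L\,|Z_{A_x}(a)|\ne0 .\tag{c}$$
By the orthogonality relations, $(\mathbf X^{-1})_{(x,\rho),L}=\operatorname{tr}\rho(a^{-1})/|Z_{A_x}(a)|$. Dividing (b) by (c) gives $\mathbf R=\mathbf XR\mathbf X^{-1}$. This proves Lemma 1.6(b) and the first formula of Theorem 1.8.

**3.4.** Put $P'=\mathbf XP\mathbf X^{-1}$ and $\delta=c(L')-c(L)$. If $\delta\le0$, then $P'_{L',L}$ and $\mathbf R_{L',L}$ are $1$ for $L'=L$ and $0$ otherwise. If $\delta>0$, then $\deg P'_{L',L}<\delta/2$ by the definition of intersection cohomology. In this case 1.2(a) becomes
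$$P'_{L',L}+\sum_{L_1;\ c(L_1)<c(L')}\mathbf R_{L',L_1}P'_{L_1,L}=q^\delta P'_{L',L}(q^{-1}).$$
The right side has only terms of degree $>\delta/2$. Hence $-P'_{L',L}$ is the part of degree $<\delta/2$ of the sum over $L_1$. Substituting this relation repeatedly into itself produces the sum in 1.7. Thus $P'=\mathbf P$, and Theorem 1.8 is proved.

## 4. Complements

**4.1.** The limit in 1.6(b) can be taken term by term. For general $(s,t)\in T\times T$, each term of $K(s\lambda_{L'}(z),t\lambda_L(z)^{-1})$ has a limit as $z\to\infty$. By the expression for $\theta_C$ in 3.2, this limit is $0$ unless $\lambda_{L'}+w\lambda_L\in\bar C$.

The Laurent polynomial in 1.6(a) thus has $z$-degree at most that of the product over $\Psi$ in 1.6(a). The leading coefficient of that product is a nonzero polynomial in $q$ at every $(s,t)$. So we may first pass to the limit, then sum, and then specialize $(s,t)$. The points of finite order are dense in $L'\times L$, so any point of $L'\times L$ may be used.

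**4.2. Example.** Take the grading of $\mathfrak{sp}_4$ used in [L5, 4.3]. The action of $H$ factors through that of $GL_2$ on $S^2\mathbf C^2$, and $K$ comes from the diagonal torus $\{(s_1,s_2)\}$. The roots are $(s_1/s_2)^{\pm1}$ and the weights are $s_1^2,s_1s_2,s_2^2$. Up to $W$ there are five residual cosets:

| coset | equations | $\lambda_L$ | $c(L)$ |
|---|---|---|---|
| $L_0$ | none | $(1,1)$ | $3$ |
| $L_2^\pm$ | $s_1=\pm1$ | $(0,1)$ | $1$ |
| $L_3^+$ | $s_1s_2=1$ | $0$ | $0$ |
| $L_3^-$ | $s=(1,-1)$ | $0$ | $0$ |

Let $\epsilon$ be either sign. Two chambers contribute to $D(L_2^\epsilon,L_3^\pm)$. By 4.1 it is the value at $s_1=\epsilon1$, $t\in L_3^\pm$ of
$$\phi(t_1/t_2)\,\frac{t_1\phi(t_1^2)^{-1}-s_1\phi(s_1^2)^{-1}}{t_1-s_1}+(t_1\leftrightarrow t_2),$$
namely $(q\mp1)/(q-1)$. The other nonzero values are
$$D(L_0,L)=q(q+1),\qquad D(L_2^\epsilon,L_2^\epsilon)=\frac{2q}{q-1},\qquad D(L_3^\pm,L_3^\pm)=\frac{2(q\mp1)}{(q-1)^2}.$$
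Hence
$$\mathbf R_{L_0,L_2^\epsilon}=\frac{q^2-1}2,\qquad\mathbf R_{L_2^\epsilon,L_3^\pm}=\frac{q-1}2,\qquad\mathbf R_{L_0,L_3^\pm}=\frac{q(q-1)(q\pm1)}2 .$$
The corresponding entries of $\mathbf P$ are $1/2$, $1/2$ and $(1\pm q)/2$. So the two local systems on the open orbit have stalk polynomials $1$ and $q$ at the origin. The nontrivial local system on the two-dimensional orbit, which lies outside the principal block, is clean.

**4.3.** We keep the notation of 2.5, with $\mu$ a rational cocharacter of $T_0$, and we fix $e\in\mathcal C_1$. Let $W_M$, $K_M$, $D_M$ be defined as in Section 1 for $\hat M=M_0\times\mathbf C^*$ acting on $\mathfrak m_1$. Put
$$\omega^\mu=\prod_{\alpha\in\Phi,\ \langle\alpha,\mu\rangle<0}\phi(\alpha)\prod_{\beta\in\Psi,\ \langle\beta,\mu\rangle<1}\phi(\beta)^{-1},\qquad
K^\mu(s,t)=\sum_{w\in W_M\backslash W}\omega^\mu(w(s))\,K_M(w(s),t).$$
Let $L\leftrightarrow(x,a)$, and let $s\in L$ have finite order. We show:
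$$\sum_iq^i\operatorname{tr}\big(a,H_c^{2i}(Y_x,\mathcal E)\big)=\sum_{L_1}\frac{\operatorname{tr}(a_1,\mathcal E_e)}{D_M(L_1,L_1)}\,\lim_{z\to0}K^\mu\big(s\lambda_L(z),\,t\lambda_{L_1}(z)\big).\tag{a}$$
Here $L_1\leftrightarrow(e,a_1)$ runs over the $W_M$-orbits of residual cosets for $\hat M$ with $c(L_1)=0$, and $t\in L_1$ has finite order.

Let $X_M$ and $\mathcal V_M$ be as in 3.2 for $(\hat M,\mathfrak m_1)$. Apply 2.8 with
$$\Gamma=H\times\hat M,\qquad U=V\oplus\mathfrak m_1,\qquad X=H\times^{P_0\times\mathbf C^*}X_M,\qquad X^\circ=H/U_0 .$$
The fibre of $\mathcal V$ at $[g,p]$ consists of the $(v,v')$ such that $g^{-1}v\in\mathfrak p_1$ and $(g^{-1}v\bmod\mathfrak u_1,\,v')\in\mathcal V_{M,p}$. Compared with $X_M$, the tangent spaces acquire the weights of $\mathfrak g_0/\mathfrak p_0$, and the fibres of $\mathcal Q$ acquire those of $V/\mathfrak p_1$. So 3.2(a) gives $F_{X^\circ}=(q-1)^rK^\mu$.

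Take the product of the slices at $x$ and $e$, with $\gamma=(\lambda_x^{-1},\lambda_e^{-1})$. Then $N^+=0$. By 2.8(c), the limit in (a) equals $(q-1)^{-r}\chi(Z';(s,t))$, where
$$Z'=\{gU_0\in H/U_0;\ g^{-1}x\in e+\mathfrak u_1\}.$$
This is a principal $\hat M_e$-bundle over $Y_x$. As in 3.3, the limit divided by $D_M(L_1,L_1)$ equals $\chi(Z'/\hat M_e^0;(s,t))$ divided by the order of the centralizer of $a_1$ in $\pi_0(\hat M_e)$.

By the orthogonality relations and 2.5(a), the right side of (a) is therefore
$$\sum_iq^i\operatorname{tr}\big(a^{-1},H_c^{2i}(Y_x,\mathcal E^*)\big).$$
Complex conjugation of coefficients identifies this with the left side, and (a) is proved.

If $M=T_0$, then $K_M=1$, and the right side of (a) is simply
$$\lim_{z\to0}\sum_{w\in W}\omega^\mu\big(w(s\lambda_L(z))\big).$$
For a $\mathbf Z$-grading, the isotypic parts of the left side of (a) are, up to normalization, the polynomials $\tilde e_{\mathcal S,\kappa}$ of [L5, 3.14]. Their values at $1$ are the dimensions of the weight spaces of the standard modules considered in [L5, 4.6].

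## References

[A] J. Antor, *Canonical bases via pairing monomials*, arXiv:2308.16254.

[BP] A. Barvinok and J. Pommersheim, *An algorithmic theory of lattice points in polyhedra*, MSRI Publ. 38 (1999).

[Bre] F. Brenti, *A combinatorial formula for Kazhdan–Lusztig polynomials*, Invent. Math. 118 (1994).

[Bri] M. Brion, *The behaviour at infinity of the Bruhat decomposition*, Comment. Math. Helv. 73 (1998).

[BK] M. Brion and S. Kumar, *Frobenius splitting methods in geometry and representation theory*, Birkhäuser, 2005.

[BD] T. Bröcker and T. tom Dieck, *Representations of compact Lie groups*, Springer, 1985.

[CG] N. Chriss and V. Ginzburg, *Representation theory and complex geometry*, Birkhäuser, 1997.

[C] D. Ciubotaru, *Multiplicity matrices for the affine graded Hecke algebra*, arXiv:0801.1526.

[DLP] C. De Concini, G. Lusztig and C. Procesi, *Homology of the zero-set of a nilpotent vector field on a flag manifold*, J. Amer. Math. Soc. 1 (1988).

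[FRW] L. Fehér, R. Rimányi and A. Weber, *Motivic Chern classes and K-theoretic stable envelopes*, arXiv:1802.01503.

[KL] D. Kazhdan and G. Lusztig, *Schubert varieties and Poincaré duality*, Proc. Sympos. Pure Math. 36 (1980).

[L1] G. Lusztig, *Intersection cohomology complexes on a reductive group*, Invent. Math. 75 (1984).

[L2] G. Lusztig, *Character sheaves, V*, Adv. Math. 61 (1986).

[L3] G. Lusztig, *Cuspidal local systems and graded Hecke algebras, I*, Publ. Math. IHÉS 67 (1988).

[L4] G. Lusztig, *Study of perverse sheaves arising from graded Lie algebras*, Adv. Math. 112 (1995).

[L5] G. Lusztig, *Graded Lie algebras and intersection cohomology*, arXiv:math/0604535.

[LY1], [LY2], [LY4] G. Lusztig and Z. Yun, *$\mathbf Z/m$-graded Lie algebras and perverse sheaves, I, II, IV*, arXiv:1602.05244, 1604.00659, 1805.10550.

[O] E. Opdam, *On the spectral decomposition of affine Hecke algebras*, J. Inst. Math. Jussieu 3 (2004).

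[S] M. Saito, *Mixed Hodge modules*, Publ. RIMS 26 (1990).

[We] A. Weber, *Hirzebruch class and Białynicki-Birula decomposition*, arXiv:1411.6594.
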